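\documentclass[12pt]{amsart}
\usepackage{enumerate,amssymb,geometry,hyperref}
\usepackage[all]{xy}

\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Sm}{Sm}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Sph}{\mathrm{S}}
\newcommand{\Un}{\mathbf{1}}
\newcommand{\Su}{\Sigma^{\infty}}
\newcommand{\Sup}{\Sigma^{\infty}_+}
\newcommand{\Om}{\Omega^{\infty}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Nn}{\mathbb{N}}
\newcommand{\Tt}{\mathbb{T}}
\newcommand{\Fp}{\mathbb{F}_p}
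\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\veff}{\mathrm{veff}}
\newcommand{\git}{/\!\!/}
\newcommand{\rref}[1]{(\ref{#1})}
\newcommand{\dref}[2]{(\ref{#1}.\ref{#2})}

\newtheorem{thm}{Theorem}
\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheoremstyle{par}{}{}{}{}{}{.}{ }{}
\theoremstyle{par}
\newtheorem{para}[theorem]{}
\numberwithin{equation}{theorem}

\begin{document}
\begin{abstract}
We prove a form of Sullivan's fixed point conjecture in motivic homotopy theory. Let $p$ be an odd prime, and $X$ a pointed smooth variety with a $\Gm$-action over an algebraically closed field of characteristic zero. If $X$ and $X^{\mu_p}$ are $\Aa^1$-connected, then the $p$-completion of the fixed locus $X^{\mu_p}$ is the space of homotopy fixed points of the $p$-completion of $X$. Nothing is assumed about the motive of $X$; in particular $X$ need not be cellular.

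For the trivial action, we obtain the analog of Miller's theorem: the space of pointed maps from $B\mu_p$ to the $p$-completion of any $\Aa^1$-connected smooth variety is contractible. The main step is a proof of the Segal conjecture for quotient stacks.
\end{abstract}

\title{The Sullivan conjecture for smooth varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
When a group $G$ of prime order $p$ acts on a finite complex $X$, three theorems of increasing strength recover the fixed set $X^G$ from Borel's construction. The localization theorem gives its equivariant cohomology, with the Euler classes inverted. Dwyer--Wilkerson \cite{DW} undo the inversion using the Steenrod algebra, and obtain the cohomology of $X^G$ itself. Finally Sullivan's conjecture gives its whole $p$-adic homotopy type, as a space of homotopy fixed points. This last statement is deep even when the action is trivial, where it is Miller's theorem \cite{Miller}; for the general case see Carlsson \cite{Carlsson} and Lannes \cite{Lannes}.

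In algebraic geometry, Haution \cite{Haution} established the first theorem at the level of the stable motivic homotopy category, and deduced the second one for motivic cohomology. The subject of this paper is the third.\\

We work over an algebraically closed field $k$ of characteristic zero, with an odd prime $p$ and the group $G=\mu_p\subset\Gm$. Let $H$ be the spectrum representing motivic cohomology modulo $p$. The \emph{completion} of a pointed motivic space $X$ is defined following Bousfield--Kan:
\[
\widehat X=\Tot R^{\bullet+1}X,\qquad\text{where } RX=\Om(H\wedge\Su X).
\]
The homotopy fixed points $(-)^{hG}$ are the equivariant maps out of the geometric universal space $EG=\Aa^\infty\smallsetminus 0$, whose quotient $BG$ classifies \'etale torsors.

\begin{thm}[Unstable concentration](See \rref{th:main}.)
\label{th:A}
Let $X$ be a smooth quasi-projective variety with a $\Gm$-action and a fixed base point. Assume that $X$ and $X^G$ are $\Aa^1$-connected. Then the natural morphism
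\[
\widehat{X^G}\to(\widehat X)^{hG}
\]
is an equivalence of motivic spaces.
\end{thm}

For instance $X$ could be the complement of any invariant closed subset $Z\not\ni 0$ in a representation $W$, as long as $Z\subset W$ and $Z^G\subset W^G$ have codimension at least two. The theorem is proved for finite motivic spaces, and this includes the $\Pp^1$-suspension of every pointed smooth $\Gm$-variety, with no connectedness assumption. Taking the action to be trivial, we obtain:

\begin{thm}[See \rref{cor:Miller}]
\label{th:B}
Let $X$ be a pointed $\Aa^1$-connected smooth quasi-projective variety, or the $\Pp^1$-suspension of any pointed smooth quasi-projective variety. Then the motivic space of pointed maps $B\mu_p\to\widehat X$ is contractible. If $X$ is simply connected and its homotopy sheaves underlie homotopy modules, then so is the motivic space of pointed maps $B\mu_p\to X$.
\end{thm}

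The condition on the homotopy sheaves holds for $2$-effective simply connected spaces \cite[\S4.1]{ABH}, such as the double $\Pp^1$-suspension of a variety.

Let us point out where these results stop short of their topological model. We do not treat the prime $2$, nor disconnected fixed loci before suspension, and the action has to extend to $\Gm$. An arbitrary $G$-variety $Z$ is thus only reached through the induced variety $(Z\times\Gm)/G$, whose fixed locus is $Z^G\times\Gm/G$.\\

The proofs of Miller and Lannes rest on the homological algebra of unstable algebras over the Steenrod algebra. For a general variety this tool is missing, since motivic cohomology has no K\"unneth formula and does not determine the motive. We follow instead the plan of Carlsson \cite{Carlsson}, who resolves $X$ by the iterates of $Q=\Om\Su$ and applies the Segal conjecture to each term. The motivic Segal conjecture for the sphere is due to Gregersen--Rognes \cite{GR}. But the spaces $Q^sX$ are not finite, and we need the following stronger statement.

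\begin{thm}[See \rref{th:Segal}]
\label{th:C}
Let $\Gamma$ be a reductive group (possibly finite), $Z$ a smooth $(\Gm\times\Gamma)$-quasi-projective variety, and $\Xc=[Z/\Gamma]$ the quotient stack. Then
\[
(\Sup\Xc)^G\to(\Sup\Xc)^{hG}
\]
is an equivalence after $p$-completion.
\end{thm}

In other words the Tate construction on $\Xc$ computes the stack of fixed points, which for the trivial action parametrizes objects of $\Xc$ together with an action of $\mu_p$. A related statement on Chow rings, involving Lannes's functor $T$, was proved by Hemminger \cite{Hemminger}.

To link the two theorems, we show in \S\ref{sect:transfers} that $QX$ may be replaced at odd primes by a union of stacks of finite \'etale schemes labelled by $X$. This relies on Bachmann's description of motivic spectra by means of finite \'etale transfers \cite{Bachmann}. The required properties of the completion are gathered in \S\ref{sect:completion}, Theorem~\ref{th:C} is proved in \S\ref{sect:Segal}, and the pieces are assembled in \S\ref{sect:Sullivan}. Let us mention that Burklund--Subramanian \cite{BS} recently found another way from the Segal conjecture to the Sullivan conjecture in topology; it goes through Mandell's theorem, which we do not use.

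\section{Equivariant motivic spectra}
Throughout, $k$, $p$, $G$ and $H$ are as in the introduction, and $V$ is the standard character of $G$. For a reductive group $\Gamma$ (not necessarily connected), we denote by $\Sm^\Gamma$ the category of smooth $\Gamma$-quasi-projective $k$-schemes, and by $\SH^\Gamma(U)$ the stable $\infty$-category of \cite{Hoyois}. We omit $\Gamma$ when it is trivial. The structure morphism of $U$ is written $\pi_U$.

\subsection{Connectivity}
\begin{para}
\label{p:conn}
The connectivity of spaces is measured on Nisnevich stalks, and that of spectra in the homotopy $t$-structure, whose heart consists of the homotopy modules. We use freely the results of Morel \cite{Morel-stable,Morel}. In particular $\Su$ and $\Om$ preserve connectivity, and connectivities add under smash products. Since varieties have finite Nisnevich dimension, a compact spectrum has no nonzero maps to sufficiently connective ones. For the same reason $Z\simeq\lim_nZ_n$ when the connectivity of $Z\to Z_n$ tends to infinity.

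As $-1$ is a square in $k$, the $n$-th power map of $\Gm$ is stably the multiplication by $n$, already among $S^1$-spectra. Moreover $2\eta=0$.
\end{para}

\begin{para}
\label{p:retract}
A homotopy module $F$ killed by $p$ is a retract of $H\wedge F$. Indeed $F$ is also killed by $\eta$, and $\underline\pi_0H=\underline\pi_0\Un/(p,\eta)$, so that $F\to\underline\pi_0(H\wedge F)$ is an isomorphism.
\end{para}

We say that a morphism $f$ is \emph{$H$-null} if $H\wedge f=0$, and an \emph{$H$-equivalence} if $H\wedge f$ is an equivalence.

\begin{lemma}
\label{lemm:ghost}
Let $C,E\in\SH(k)$, with $C$ compact and $E$ bounded below. There is an integer $m$ such that every composite $E'\to E$ of $m$ morphisms which are $H$-null induces the zero map $[C,E'/p]\to[C,E/p]$.
\end{lemma}
\begin{proof}
For $n$ large $[C,E/p]$ injects into $[C,\tau_{\le n}(E/p)]$. The spectrum $\tau_{\le n}(E/p)$ is an extension of finitely many, say $m$, shifts of homotopy modules killed by $p$. By \rref{p:retract} a map to such a shift vanishes after precomposition with an $H$-null morphism. We conclude by induction on the length of the extension.
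\end{proof}

\subsection{Fixed points and twists}
\begin{para}
\label{p:presheaves}
Let $\Pc^G$ be the $\infty$-category of pointed presheaves on $\Sm^G$ which take finite sums to products, and $\Pc$ its non-equivariant version. It is freely generated under sifted colimits by the ordinary category $\Sm^G_+$ of the objects $Z_+$ for $Z\in\Sm^G$ \cite[Lemma~2.1]{BH}. A morphism $Z_+\to Z'_+$ is an equivariant morphism to $Z'$ from an open and closed part of $Z$. An object of $\Pc$ is called \emph{connected} if its motivic localization is so.
\end{para}

\begin{para}
\label{p:twists}
Let $Y\in\Pc^G$. Its restriction to the schemes with trivial action is denoted by $Y^G\in\Pc$. For a $G$-torsor $P\to U$ with $U\in\Sm$, the \emph{twist} $Y_P$ is the presheaf $W\mapsto Y(W\times_UP)$ on smooth $U$-schemes. The twist by the trivial torsor over $k$ is the underlying object $Y^e\in\Pc$. We set $Y_{hG}=\colim_{P\to U}\pi_{U\sharp}Y_P$. When $Y=Z_+$, we thus obtain the fixed locus $Z^G$, the twisted form $(P\times Z)/G$ and the stack $[Z/G]$, each with a disjoint base point.

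Let $EG=\colim_{P\to U}P$. It is motivically equivalent to the union of the schemes $V^{\oplus N}\smallsetminus0$. If $Y$ is a motivic $G$-space we set $Y^{hG}(W)=\Map(EG\times W,Y)$. A morphism which is an equivalence on all twists is one on $(-)^{hG}$.
\end{para}

\begin{para}
\label{p:lc}
We say that $Y$ is \emph{locally constant} if each $Y_P$ is equivalent to $\pi_U^*Y^e$, Zariski locally on $U$. In this case $Y_{hG}$ is built by colimits from objects $U_+\wedge Y^e$, hence is connected when $Y^e$ is so.
\end{para}

\begin{para}
\label{p:GH}
Similarly $E\in\SH^G(k)$ has twists $E_P\in\SH^G(P)\simeq\SH(U)$, and twisting commutes with $\Su$, $\Om$ and limits. We have the spectra $E^G$, $E^{hG}=\underline{\Hom}(EG_+,E)^G$ and $E_{hG}=\colim\pi_{U\sharp}E_P$ in $\SH(k)$. By \cite{GH}, the cofibre sequence
\begin{equation}
\label{eq:EG}
\Sup EG\to\Un\to\colim_N\Sph^{NV}
\end{equation}
induces a natural $\SH(k)$-linear cofibre sequence
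\begin{equation}
\label{eq:separation}
E_{hG}\to E^G\to\Phi E.
\end{equation}
Here $\Phi$ is symmetric monoidal, preserves colimits, and satisfies $\Phi\Su Y=\Su Y^G$. (This is the form taken here by the concentration theorem of \cite{Haution}.)
\end{para}

\section{Completion}
\label{sect:completion}
The statements of this section go back to Bousfield--Kan \cite{BK} in topology; see \cite{BEM} for a general study of such resolutions of motivic spaces.

\subsection{Formal properties}
\begin{para}
\label{p:kappa}
The formulas $RZ=\Om(H\wedge\Su Z)$ and $\widehat Z=\Tot R^{\bullet+1}Z$ make sense over any $U\in\Sm$, and commute with smooth pullback. Giving $H$ the trivial action, they also make sense for $Y\in\Pc^G$, and $(\widehat Y)_P=\widehat{Y_P}$. The left adjoint of $(-)^G$ commutes with $H\wedge\Su$, whence a natural morphism
\[
\kappa_Y\colon\widehat{Y^G}\to(\widehat Y)^G\to(\widehat Y)^{hG}.
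\]
A motivic space $Z$ is called \emph{complete} if $Z\to\widehat Z$ is an equivalence.
\end{para}

\begin{lemma}
\label{lemm:formal}
The following hold over $k$, and the first two over any $U\in\Sm$.
\begin{enumerate}[(i)]
\item\label{f:1} Completion inverts $H$-equivalences.
\item\label{f:2} If a coaugmented cosimplicial object $Z\to Z^\bullet$ becomes split as an $H$-module after applying $H\wedge\Su$, then $\widehat Z\simeq\Tot\widehat{Z^\bullet}$.
\item\label{f:3} If $N$ is an $H$-module, then every retract of $\Om N$ is complete.
\item\label{f:4} Completion preserves finite products.
\item\label{f:5} If the connectivity of $Z\to Z_n$ tends to infinity, then $\widehat Z\simeq\lim_n\widehat{Z_n}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each $R^{t+1}Z$ is a functor of the module $H\wedge\Su Z$, which gives \eqref{f:1} and \eqref{f:2}. The functor $R$ preserves the connectivity of morphisms, which gives \eqref{f:5}. The resolution of $\Om N$ is split, whence \eqref{f:3}. The module $H\wedge\Su(Z\times Z')$ is a functor of $H\wedge\Su Z$ and $H\wedge\Su Z'$. Thus by \eqref{f:2} the completion of $Z\times Z'$ is the limit of those of $R^{s+1}Z\times R^{t+1}Z'$. These spaces are complete by \eqref{f:3}, and \eqref{f:4} follows.
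\end{proof}

\subsection{Infinite loop spaces}
\begin{lemma}
\label{lemm:fibration}
Let $N\in\SH(k)$ be $2$-connective and $K=\Om N$. Let $Z$ be the fibre of a morphism $B\to K$ of pointed motivic spaces, with $B$ connected. Then $\widehat Z$ is the fibre of $\widehat B\to\widehat K$.
\end{lemma}
\begin{proof}
Let us call a cube of connected sheaves \emph{good} if each face of dimension $d\ge1$ is $d$-cartesian. The functor $R$ preserves good cubes. Indeed by the dual Blakers--Massey theorem \cite[Theorem~2.6]{Goodwillie}, applied on stalks, a face of dimension $d$ of a good cube is $(2d-1)$-cocartesian. After applying $H\wedge\Su$ its total cofibre is therefore $2d$-connective, and its total fibre is $d$-connective.

For a finite set $I$, let $K^I=\Om(N\wedge I_+)$ and $Z^I=B\times_KK^I$, where $K^I\to K$ is the sum. This defines a cosimplicial object $Z^\bullet$ under $Z^\varnothing=Z$. In the cube formed by the subsets $I\subset\{0,\dots,n\}$, the faces of dimension at least two are cartesian, and the edges have the connected fibre $\Omega K$. This cube is thus good, and so $R^{t+1}Z\to\Tot_nR^{t+1}Z^\bullet$ is $(n+1)$-connected for every $t$. Passing to the limit, we get $\widehat Z\simeq\Tot\widehat{Z^\bullet}$. Taking $B=K$ shows that $\Tot\widehat{K^\bullet}$ is contractible.

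When $I\neq\varnothing$, the map $K^I\to K$ is the projection to a factor. By \dref{lemm:formal}{f:4} we have $\widehat{Z^I}=\widehat B\times_{\widehat K}\widehat{K^I}$, and the lemma follows.
\end{proof}

\begin{proposition}
\label{prop:loop}
Let $E\in\SH(k)$ be $1$-connective. Then each $\Om(E/p^n)$ is complete, and the resulting morphism $\widehat{\Om E}\to\lim_n\Om(E/p^n)$ is an equivalence.
\end{proposition}
\begin{proof}
The Postnikov tower of $E/p^n$ may be refined so that its layers are of the form $\Sigma^mF$, with $m\ge1$ and $F$ a homotopy module killed by $p$. The first statement follows from \rref{p:retract}, \dref{lemm:formal}{f:3}, \rref{lemm:fibration} and \dref{lemm:formal}{f:5}.

Set $\Psi(E)=\widehat{\Om E}$. We have $\Psi(E)=\Omega\Psi(\Sigma E)$ by \rref{lemm:fibration}, so it will suffice to prove that the fibre of $\Psi(\Sigma E)\to\lim_n\Psi(\Sigma E/p^n)$ over the base point is contractible. By \rref{lemm:fibration} again, this fibre is the limit of $\Psi(\Sigma E)$ along the self-map $\Psi(p)$. As $\Psi$ preserves products, this self-map is the $p$-th power map of the loop space $\Psi(\Sigma E)=\Omega^2\Psi(\Sigma^3E)$. The limit is thus the space of pointed maps from $S^2[1/p]$ to $\Psi(\Sigma^3E)$. It is contractible, because the target is a limit of spaces $\Om N$ with $N$ an $H$-module.
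\end{proof}

\section{Finite \'etale transfers}
\label{sect:transfers}
\subsection{Labelled finite \'etale schemes}
\begin{para}
\label{p:T}
A presheaf \emph{with transfers} on $\Sm^G$ is a presheaf, taking finite sums to products, on the category of equivariant spans $U\leftarrow D\to Z$ with $D\to U$ finite \'etale. Freely adding transfers and then forgetting them yields a monad $T$ on $\Pc^G$, which preserves sifted colimits. For an unpointed presheaf $\Xc$, the space $T(\Xc_+)(U)$ classifies finite \'etale $G$-schemes $D\to U$ together with a point of $\Xc(D)$.

We use the same notation for the trivial group, and over other bases. (The $T$-algebras are the normed monoids of \cite{BHop}.) The above description shows that $T$ commutes with twisting and smooth pullback. In particular $TY$ is locally constant when $Y$ is so.

If $G$ acts trivially on $U$, then $D$ is the disjoint union of $D^G$ and of a scheme with a free action. Therefore
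\begin{equation}
\label{eq:TG}
(TY)^G\simeq T(Y^G\vee Y_{hG}),
\end{equation}
first for $Y\in\Sm^G_+$, and then for all $Y\in\Pc^G$ by taking sifted colimits.
\end{para}

\begin{para}
\label{p:Bachmann}
Let $\Sc^G$ be the symmetric monoidal $\infty$-category of $\Aa^1$-invariant Nisnevich sheaves of spectra with transfers on $\Sm^G$, and $\gamma\colon\Pc^G\to\Sc^G$ the free functor. Forgetting the transfers commutes with motivic localization, and $T$ preserves motivic equivalences. The main theorem of \cite{Bachmann} asserts that inverting $\Pp^1$, with the trivial action, yields $\SH^G(k)$. We thus have an adjunction
\[
\sigma\colon\Sc^G\rightleftarrows\Sc^G[(\Pp^1)^{-1}]\simeq\SH^G(k):\omega\qquad\text{such that }\sigma\gamma=\Su,
\]
and similarly over other bases, compatibly with pullbacks. Its unit is
\begin{equation}
\label{eq:unit}
u_E\colon E\to\omega\sigma E=\colim_n\Omega^n_{\Pp^1}\Sigma^n_{\Pp^1}E.
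\end{equation}
We obtain natural morphisms $TY\to\Om\Su Y$ and $\Su TY\to\Su Y$. Since $\Su$ factors through the functor freely adding transfers, the cosimplicial object $\Su Y\to\Su T^{\bullet+1}Y$ is split.
\end{para}

\begin{para}
\label{p:connected}
We write $\Sc$ when the group is trivial. The objects $\gamma(Z_+)$ generate a $t$-structure on $\Sc$, for which forgetting the transfers is $t$-exact and conservative.

Let $Z\in\Pc$ be connected. Then so is $TZ$, as finite \'etale schemes over a henselian local scheme are finite sums of such schemes. The motivic localization of $TZ$ is thus a connected $E_\infty$-monoid, whose homotopy sheaves are strictly $\Aa^1$-invariant by \cite{Morel}. Its deloopings are therefore $\Aa^1$-local, so that it is the space underlying $\gamma Z$.
\end{para}

\subsection{Quotients by finite groups}
\begin{para}
Let $\Gamma$ be a finite group. An \emph{orbit} over $U\in\Sm$ is a finite \'etale $U$-scheme $W$ with a $\Gamma$-action over $U$ such that $W/\Gamma=U$. For $Z\in\Sm^\Gamma$, we let $\Orb(Z)(U)$ be the classifying space of the category of orbits over $U$ equipped with an equivariant morphism to $Z$. We have a morphism $\Orb(Z)\to Z/\Gamma$ of presheaves on $\Sm$.
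\end{para}

\begin{lemma}
\label{lemm:orbits}
The morphism $\Orb(Z)_+\to(Z/\Gamma)_+$ induces an equivalence of motivic $S^1$-spectra.
\end{lemma}
\begin{proof}
Both functors commute with $-\times\Aa^1$. Let us check that they take equivariant Nisnevich squares to pushouts of sheaves. Let $Z'\to Z$ be an equivariant \'etale morphism which is an isomorphism over an invariant closed subscheme $C$. A morphism to $Z$ from an orbit over a henselian local scheme either avoids $C$, or has a unique lift to $Z'$. This settles the case of $\Orb$. On the other hand $Z'\to Z$ preserves the stabilizers along $C$, hence $Z'/\Gamma\to Z/\Gamma$ is \'etale near $C/\Gamma$ and an isomorphism over it. This settles the case of the quotient.

The cofibre of our morphism thus extends to a colimit-preserving functor $c$ from motivic $\Gamma$-spaces to $S^1$-spectra. If $Z\to Z/\Gamma$ is \'etale then $c(Z)=0$, because the orbits lying over a given morphism $U\to Z/\Gamma$ have the final object $U\times_{Z/\Gamma}Z$.

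We proceed by induction on a set of subgroups, stable under conjugation and passage to subgroups, which contains all stabilizers of $Z$. Let $\Delta$ be maximal in this set, and $C$ the union of the translates of $Z^\Delta$. Then $C$ is smooth and \'etale over $C/\Gamma$, so that $c(C)=0$. Let $N$ be its normal bundle. We have $c(N)=0$ by homotopy invariance. Neither $Z\smallsetminus C$ nor $N\smallsetminus C$ has a point fixed by $\Delta$, hence $c$ vanishes on both by induction. The purity equivalence $Z/(Z\smallsetminus C)\simeq N/(N\smallsetminus C)$ of \cite[\S3.5]{Hoyois} gives $c(Z)=0$.
\end{proof}

\begin{para}
Viewing spans as finite correspondences defines a symmetric monoidal functor $\lambda\colon\Sc\to\DM^{\mathrm{eff}}(k)$, whose right adjoint $\lambda_*$ preserves colimits. The object $\lambda_*\lambda\Un$ is the constant sheaf $\Zz$. The next statement is parallel to the description of motivic cohomology by framed correspondences in \cite{Hoyois-framed}.
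\end{para}

\begin{lemma}
\label{lemm:Z}
For every $E\in\Sc$, the morphism $\Zz\otimes E\to\lambda_*\lambda E$ is an equivalence.
\end{lemma}
\begin{proof}
We may assume that $E=\gamma(Z_+)$ with $Z\in\Sm$. For a presheaf of spaces with transfers $M$, we have
\[
(M\otimes T(Z_+))(U)=\colim_{U\leftarrow D\to Z}M(D),
\]
where the morphisms $D\to D'$ over $U\times Z$ act by transfer. Indeed this holds when $M$ is representable, and both sides preserve sifted colimits. For $M=\Nn$ we obtain the classifying space of the category of pairs $(D,m)$, where $D$ is a span and $m\colon D\to\Nn$ is locally constant.

Consider the pairs of total multiplicity $n$ over $U$, and let $\Gamma=\Sigma_n$. To $(D,m)$ we associate the $\Gamma$-orbit parametrizing the maps $\{1,\dots,n\}\to D$ whose fibres have cardinalities $m$; it maps equivariantly to $Z^n$. This functor has a left adjoint, which takes an orbit $W\to Z^n$ to $(W\times\{1,\dots,n\})/\Gamma$, the multiplicities being the cardinalities of the orbits of the stabilizers in $\{1,\dots,n\}$. Therefore $\Nn\otimes T(Z_+)\simeq\coprod_n\Orb(Z^n)$.

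By \cite[Theorem~6.8]{SV}, the presheaf $\coprod_nZ^n/\Sigma_n$ is the monoid of effective finite correspondences to $Z$. The morphism of $E_\infty$-monoids from $\Nn\otimes T(Z_+)$ to the latter is an $S^1$-stable motivic equivalence by \rref{lemm:orbits}. The same is then true for the iterated bar constructions, and so for the associated spectra, which are $\Zz\otimes E$ and $\lambda_*\lambda E$.
\end{proof}

\subsection{Comparison with the stable category}
\begin{lemma}
\label{lemm:pi0}
The fibre of $\Un[1/2]\to\Zz[1/2]$ in $\Sc$ is $1$-connective.
\end{lemma}
\begin{proof}
The sheaf $F=\underline\pi_0\Un[1/2]$ is the universal strictly $\Aa^1$-invariant sheaf of $\Zz[1/2]$-modules receiving an additive invariant $D\mapsto\langle D\rangle$ of finite \'etale covers. We must show that $\langle D\rangle=\deg D$. We argue as in Serre's splitting principle \cite{Serre}, using that $F$ is unramified \cite{Morel}. In particular it suffices to consider \'etale algebras over fields.

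The Kummer double cover $D$ of $\Gm$ gives a pointed morphism $\langle D\rangle-2\colon\Gm\to F$. It vanishes after precomposition with the squaring map, hence is zero by \rref{p:conn}. This proves the claim for quadratic algebras.

Let now $D$ be the cover defined by the universal monic polynomial of degree $n$, over the complement of the discriminant in $\Aa^n$. Over the henselization at the generic point of the discriminant, this polynomial is the product of a quadratic factor and of a separable one. Thus $\langle D\rangle$ is unramified there, and lies in $F(\Aa^n)=F(k)$. Evaluating at a rational point gives $\langle D\rangle=n$. Every \'etale algebra over an extension of $k$ is defined by a polynomial, which concludes the proof.
\end{proof}

\begin{proposition}
\label{prop:unit}
If $E\in\Sc$ is connective, then $u_E$ is an equivalence after inverting $2$.
\end{proposition}
\begin{proof}
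Let $c(E)$ be the cofibre of $u_E[1/2]$. The functor $c$ is exact and preserves connectivity. By \rref{lemm:Z}, \eqref{eq:unit} and Voevodsky's cancellation theorem \cite{Vo-cancel}, we have $c(\Zz\otimes E)=0$ for all $E$. Thus $c(E)\simeq c(I^{\otimes n}\otimes E)$ for all $n\ge1$, where $I$ is the fibre considered in \rref{lemm:pi0}. It follows that $c(E)$ is infinitely connective, hence zero.
\end{proof}

\begin{corollary}
\label{cor:TQ}
Let $Y\in\Pc^G$ be locally constant, with $Y^e$ and $Y^G$ connected. Then $TY$ has the same properties, and $TY\to\Om\Su Y$ induces $H$-equivalences on the fixed points and on all twists.
\end{corollary}
\begin{proof}
The first statement follows from \rref{p:lc}, \rref{p:T} and \rref{p:connected}. Let $Z\in\Pc$ be connected. By \rref{p:connected} and \rref{prop:unit}, the morphism $TZ\to\Om\Su Z$ localizes to a morphism of connected infinite loop spaces which is an isomorphism on homotopy sheaves after inverting $2$. It is thus a $\Zz[1/2]$-homology equivalence on stalks, and so an $H$-equivalence. Taking $Z=Y^e$ gives the statement on twists, which is local on $U$.

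The functor $(-)^G\colon\Sc^G\to\Sc$ commutes with colimits and with $\Omega_{\Pp^1}$. By \eqref{eq:TG} it takes $\gamma Y$ to $\gamma(Y^G\vee Y_{hG})$, and so also commutes with $\Sigma_{\Pp^1}$. In view of \eqref{eq:unit}, it takes $u_{\gamma Y}$ to $u_{\gamma Z}$ for $Z=Y^G\vee Y_{hG}$. This gives the statement on fixed points.
\end{proof}

\section{The Segal conjecture for quotient stacks}
\label{sect:Segal}
\subsection{A residue map}
\begin{para}
\label{p:Singer}
Let $\Ac$ be the classical modulo $p$ Steenrod algebra. A morphism of $\Ac$-modules is a \emph{$\Tor$-equivalence} if it induces an isomorphism on $\Tor^{\Ac}_*(\Fp,-)$. Let $L=\Fp[u,v^{\pm1}]/(u^2)$ be the localized cohomology of the cyclic group of order $p$, and $\Res\colon L\to\Fp$ the coefficient of $uv^{-1}$. This is an $\Ac$-linear map of degree one.

Let $M=\Fp[x]=\Fp[x_1,\dots,x_r]$ be the cohomology of $(\mathbb{CP}^\infty)^r$. The Singer construction on $M$ is, up to suspension, the $L$-submodule of $L\otimes M$ generated by the elements $\sum_i(-1)^iv^{-i(p-1)}\mathrm{P}^i(m)$ for $m\in M$, and its evaluation map is induced by $\Res$. This map is a $\Tor$-equivalence by the theorem of Gunawardena and Miller \cite[Theorem~1.3]{AGM} (see also \cite[\S3]{LNR}). Explicitly, we have a $\Tor$-equivalence
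\begin{equation}
\label{eq:Singer}
\Res\colon L[x_1^p-v^{p-1}x_1,\dots,x_r^p-v^{p-1}x_r]\to\Fp[x].
\end{equation}
\end{para}

\begin{para}
\label{p:epsilon}
Let $\Lambda$ be a finite family of linear forms $\ell(v,x)$ over $\Fp$. Consider the $\Ac$-module $M_\Lambda=L[x]\theta$, where $\theta$ is a Thom class for $\Lambda$: it has degree $2|\Lambda|$, is killed by the Bockstein, and has total reduced power $\theta\prod_\ell(1+\ell^{p-1})$. For $a\in\Fp^r$, let $\theta_a$ be a Thom class for the family of the forms $\ell(0,x)$ such that $\ell(1,a)=0$. We define $\varepsilon_\Lambda\colon M_\Lambda\to N_\Lambda=\bigoplus_a\Fp[x]\theta_a$ by
\[
\varepsilon_\Lambda(f(x)\theta)=\sum_{a\in\Fp^r}\Res\Big(f(x+av)\prod_{\ell(1,a)\ne0}\ell(v,x+av)\Big)\theta_a.
\]
\end{para}

\begin{lemma}
\label{lemm:Tor}
The morphism $\varepsilon_\Lambda$ is a $\Tor$-equivalence.
\end{lemma}
\begin{proof}
Assume first that $\Lambda=\varnothing$. The group $\Fp^r$ acts on $L[x]$ by $x\mapsto x+av$, and on the target by permuting the summands. The map $\varepsilon_\Lambda$ is equivariant. Both sides are free over the group algebra (for the source, use the variables $x_i/v$). A composition series of this algebra thus induces finite filtrations by $\Ac$-submodules, on each subquotient of which $\varepsilon_\Lambda$ is isomorphic to the morphism induced on invariants. The latter is \eqref{eq:Singer}.

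We proceed by induction on $|\Lambda|$, for all $r$ at once. Write $\Lambda=\Lambda'\sqcup\{\ell\}$. If $\ell=0$, then $\varepsilon_\Lambda$ is a suspension of $\varepsilon_{\Lambda'}$. Otherwise consider the injection $M_\Lambda\to M_{\Lambda'}$ given by $\theta\mapsto\ell\theta'$. It is compatible with the injection $N_\Lambda\to N_{\Lambda'}$ sending $\theta_a$ to $\theta'_a$ if $\ell(1,a)\neq0$, and to $\ell(0,x)\theta'_a$ if $\ell(1,a)=0$. If $\ell$ is a multiple of $v$, both maps are bijective. If not, a substitution $x\mapsto gx+bv$ allows us to assume that $\ell=x_r$. The morphism of cokernels is then the map $\varepsilon$ attached to the restriction of $\Lambda'$ to $x_r=0$, and we conclude by the five lemma.
\end{proof}

\subsection{Segal spectra}
\begin{definition}
For $E\in\SH^G(k)$, the spectra $E\langle N\rangle=(\Sph^{-NV}\wedge E)^G$ form a tower as $N$ varies. We call $E$ a \emph{Segal spectrum} if the tower of groups $[C,E\langle N\rangle/p]$ is pro-zero for every compact $C\in\SH(k)$.
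\end{definition}

\begin{para}
\label{p:Segal}
Segal spectra form a thick subcategory. It is stable under smashing with compact objects of $\SH(k)$, as those are dualizable in characteristic zero. If $E$ is a Segal spectrum then $\lim_NE\langle N\rangle/p=0$, hence by \eqref{eq:EG} we have
\[
(E/p^n)^G\xrightarrow{\sim}(E/p^n)^{hG}\quad\text{for all }n.
\]
\end{para}

\begin{para}
\label{p:quotient}
For a presheaf $\Xc$ on $\Sm^G$, we set $\SH^G(\Xc)=\lim_{U\to\Xc}\SH^G(U)$. The pullback from $\SH^G(k)$ has the left adjoint $\pi_\sharp\colon E\mapsto\colim_U\pi_{U\sharp}E_U$. We use the same notation without group action.

Let $\Gamma$ be a reductive group, and $\Bc\Gamma$ the presheaf of $G$-equivariant $\Gamma$-torsors. Twisting by these torsors, and restricting from $\Gm$ to $G$, defines a symmetric monoidal colimit-preserving functor $\SH^{\Gm\times\Gamma}(k)\to\SH^G(\Bc\Gamma)$. Composing with $\pi_\sharp$, we obtain an $\SH(k)$-linear functor
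\[
\SH^{\Gm\times\Gamma}(k)\to\SH^G(k),\qquad E\mapsto E\git\Gamma.
\]
It takes $\Sup Z$ to $\Sup[Z/\Gamma]$, where the stack is viewed as the presheaf of $G$-equivariant morphisms to it. If $\Gamma'\subset\Gamma$ is reductive, the fibres of $\Bc\Gamma'\to\Bc\Gamma$ are the twisted forms of $\Gamma/\Gamma'$, and the projection formula gives
\begin{equation}
\label{eq:induction}
((\Gamma/\Gamma')_+\wedge E)\git\Gamma\simeq E\git\Gamma'.
\end{equation}
\end{para}

\subsection{The case of tori}
In this section $\Tt=\Gm^r$.

\begin{para}
\label{p:coh}
We recall some facts from \cite{Vo-power,Vo-EM,Vo-BK}. We have $H^{*,*}(k)=\Fp[\tau]$ with $\tau$ of bidegree $(0,1)$. Since $p$ is odd, the dual motivic Steenrod algebra is $\Fp[\tau]\otimes\Ac_*$, where $\Ac_*$ is dual to $\Ac$, and $\tau$ is primitive. For $U\in\Sm$, the group $H^{i,j}(U)$ vanishes unless $0\le i\le2\dim U$; this follows from the Beilinson--Lichtenbaum theorem and the coniveau spectral sequence.

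The module $H\wedge\Sup(BG\times B\Tt)$ is a sum of Tate motives, and its cohomology is $\Fp[\tau,u,v,x]/(u^2)$. Here $u$ has bidegree $(1,1)$, while $v$ and the $x_i$ have bidegree $(2,1)$. The Steenrod operations act on these classes, and on Thom classes, by the classical formulas.
\end{para}

\begin{lemma}
\label{lemm:boundary}
The boundary $\partial\colon\Un\to\Sigma(\Sph^{-NV})_{hG}$ in \eqref{eq:separation} induces $c\cdot\Res$ in cohomology for all $N\ge1$, for some $c\in\Fp^\times$.
\end{lemma}
\begin{proof}
The cohomology of $(\Sph^{-NV})_{hG}$ has the $\Fp[\tau]$-basis $v^j,uv^j$ for $j\ge-N$. For degree reasons $\partial^*=c\cdot\Res$ with $c\in\Fp$, and $c$ does not depend on $N$ by naturality.

Assume that $c=0$. Then $1\in H_{0,0}(\Un)$ lifts to $H_{0,0}((\Sph^{-NV})^G)$. The image $z\in H_{0,0}(\Un^G)$ of such a lift differs from the unit by an element of $H_{0,0}(BG)$. This group is generated by the class of the orbit $G$, which is mapped to $p=0$ by the forgetful morphism $\Un^G\to\Un$. Thus $z$ is mapped to $1$. This is absurd, since $\Sph^{-NV}\to\Un$ vanishes when the action is forgotten.
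\end{proof}

\begin{proposition}
\label{prop:Thom}
If $W$ is a representation of $\Gm\times\Tt$, then $E=\Sph^W\git\Tt$ is a Segal spectrum.
\end{proposition}
\begin{proof}
We have $E=\Su Y$, where $Y=[W/\Tt]/[(W\smallsetminus0)/\Tt]$. An equivariant structure on a $\Tt$-torsor over a connected scheme with trivial action is an element $a\in\Hom(G,\Tt)=\Fp^r$. Thus $Y^G$ is the wedge of the Thom spaces over $B\Tt$ of the subspaces of $W$ fixed by the graphs of the morphisms $a$. By \eqref{eq:separation} the spectrum $E\langle N\rangle$ is the fibre of
\[
\partial\colon\Su Y^G\to B_N=\Sigma(\Sph^{-NV}\wedge E)_{hG},
\]
and $\Sigma^{-1}B_N$ is the Thom spectrum of $W-NV$ over $BG\times B\Tt$.

Let $\Lambda$ be the family of the weights of $W$ modulo $p$. Up to suspension and extension of scalars to $\Fp[\tau]$, the cohomology of $Y^G$ is $N_\Lambda$, and that of $B_N$ is the submodule $M_N\subset M_\Lambda$ where $v$ has exponent at least $-N$. By naturality with respect to $Y^G\to Y$, the morphism $\partial$ is the smash product of $Y^G$ with the boundary of \rref{lemm:boundary}, followed by the morphism induced by $Y^G\to Y$ on homotopy orbits. Over the component $a$, the latter substitutes $x+av$ for $x$, and restricts $\theta$ to the product of $\theta_a$ with the Euler class of the non-fixed part. Therefore $\partial^*$ is the restriction of $c\cdot\varepsilon_\Lambda$ to $M_N$.

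Let $C=\Sigma^{i,j}\Sup U$ with $U\in\Sm$. By \rref{p:coh}, the cohomology of the cosimplicial group $[\Sigma^{*,*}C,H^{\wedge\bullet+1}\wedge B_N]$ is that of the $\Ac_*$-comodule $M_N^\vee\otimes H^{*,*}(U)$, up to a shift of degrees. The same holds for $\Su Y^G$, with $N_\Lambda$ in place of $M_N$. The groups $\Tor^{\Ac}_s(\Fp,M_N)$ and $\Tor^{\Ac}_s(\Fp,N_\Lambda)$ are finite in each degree, and by \rref{lemm:Tor} the second is the colimit of the first. Dually
\[
\Tor^{\Ac}_s(\Fp,N_\Lambda)^\vee\to\{\Tor^{\Ac}_s(\Fp,M_N)^\vee\}_N
\]
is a pro-isomorphism in each degree. The filtration of $H^{*,*}(U)$ by the cohomological degree is finite, and its subquotients are trivial comodules. We deduce that $\partial$ induces a pro-isomorphism on each term of the $E_2$-page of the Adams spectral sequence of maps from $C$.

The spectral sequence of the partial totalization $\Tot_s$ has finitely many columns, and agrees on the $E_2$-page with the Adams spectral sequence except in the column $s$. The discrepancy there is killed by the transition from $\Tot_{s+1}$. It follows that the system of groups
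\[
[C,\Tot_s(H^{\wedge\bullet+1}\wedge E\langle N\rangle)],
\]
indexed by the pairs $(s,N)$, is pro-zero. This property extends to all compact $C$, and therefore also holds for $E\langle N\rangle/p$.

Finally, the fibre of $E\langle N\rangle\to\Tot_s(H^{\wedge\bullet+1}\wedge E\langle N\rangle)$ maps to $E\langle N\rangle$ through a composite of $s+1$ morphisms which are $H$-null. As $E\langle N\rangle$ is bounded below, \rref{lemm:ghost} shows that, for given $C$ and $N$, the group $[C,E\langle N\rangle/p]$ injects into $[C,\Tot_s(H^{\wedge\bullet+1}\wedge E\langle N\rangle/p)]$ when $s$ is large. The proposition follows.
\end{proof}

\begin{corollary}
\label{cor:torus}
If $E\in\SH^{\Gm\times\Tt}(k)$ is compact, then $E\git\Tt$ is a Segal spectrum.
\end{corollary}
\begin{proof}
Write $\Tt'=\Gm\times\Tt$, and let $\mathcal C\subset\SH^{\Tt'}(k)$ be the thick subcategory generated by the objects $C\wedge\Sph^W$, with $C\in\SH(k)$ compact and $W$ a representation. By \rref{prop:Thom} and \rref{p:Segal}, it will suffice to show that $\mathcal C$ contains all compact objects.

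The category $\mathcal C$ is stable under smash products. For a character $\chi$, it contains $\Sup(\chi\smallsetminus0)$. As $\chi$ becomes trivial over $\chi\smallsetminus0$, the fibre of $\Sph^{-\chi}\to\Un$ is $\Sigma^{-2,-1}\Sup(\chi\smallsetminus0)$, and so $\Sph^{-\chi}\in\mathcal C$. Each quotient $\Tt'/A$ is a product of schemes $\chi\smallsetminus0$, hence its spectrum lies in $\mathcal C$.

It remains to see that $\Sup Z\in\mathcal C$ for $Z\in\Sm^{\Tt'}$. We prove this for the Thom spectrum of any equivariant vector bundle over $Z$, by induction on $\dim Z$. By \cite[Proposition~4.10]{Thomason}, each component of $Z$ has a dense invariant open subscheme $U\times\Tt'/A$, with trivial action on $U$. After shrinking $U$ the bundle comes from a representation of $\Tt'$, since the characters of $A$ extend to $\Tt'$. Stratifying the complement by smooth invariant subschemes, we conclude by purity.
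\end{proof}

\subsection{Descent from the flag variety}
\begin{para}
Let $\Gamma=\GL_n$, with maximal torus $\Tt$ and flag variety $\Fl$. We let $\Gm$ act trivially on $\Fl$. The spectrum $F=\Sup\Fl\in\SH^{\Gm\times\Gamma}(k)$ is dualizable \cite{Hoyois}. It is equivalent to $\Sup(\Gamma/\Tt)$, since $\Gamma/\Tt\to\Fl$ is a tower of affine bundles. We let $j\colon J\to\Un$ be the fibre of $\Un\to F^\vee$.
\end{para}

\begin{lemma}
\label{lemm:null}
For any $E\in\SH^{\Gm\times\Gamma}(k)$ and $N\in\Nn$, the morphism $((j\wedge j\wedge E)\git\Gamma)\langle N\rangle$ is $H$-null.
\end{lemma}
\begin{proof}
By \eqref{eq:separation}, it will suffice to show that $(j\wedge E)\git\Gamma$ becomes $H$-null after applying $\Phi$, and after applying $(\Sph^{-NV}\wedge-)_{hG}$, for every $E$.

For $U\in\Sm^G$, taking fixed loci and twisted forms gives symmetric monoidal colimit-preserving functors $\SH^G(U)\to\SH(U^G)$ and $\SH^G(U)\to\SH([U/G])$, natural in $U$. Their composites with $\pi_\sharp$ are $\Phi\pi_{U\sharp}$ and $(\pi_{U\sharp}-)_{hG}$, as one checks on the generators $\Sph^{-W}\wedge\Sup U'$. Let us pass to the colimit over $U\to\Bc\Gamma$. We obtain
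\[
\Phi(E\git\Gamma)=\pi_\sharp\varphi(E)\quad\text{and}\quad(\Sph^{-NV}\wedge E\git\Gamma)_{hG}=\pi_\sharp(\Sph^{-NV}\wedge\psi(E)),
\]
for exact symmetric monoidal functors $\varphi$ and $\psi$, with values in $\SH((\Bc\Gamma)^G)$ and $\SH(BG\times B\Gamma)$ respectively.

Now $\psi(F)$ is the spectrum of a flag bundle. Over each component of $(\Bc\Gamma)^G$, the object $\varphi(F)$ is the spectrum of the scheme of invariant flags, one component of which is the product of the flag bundles of the eigenbundles. By the projective bundle theorem, the morphisms $H\wedge\varphi(F)\to H$ and $H\wedge\psi(F)\to H$ have $H$-linear sections. Dualizing, we see that $\varphi(j)$ and $\psi(j)$ are $H$-null, which implies the statement.
\end{proof}

\begin{theorem}
\label{th:Segal}
Let $\Gamma$ be a reductive group and $Z\in\Sm^{\Gm\times\Gamma}$. Then $\Sup[Z/\Gamma]$ is a Segal spectrum.
\end{theorem}
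\begin{proof}
Replacing $Z$ with $(Z\times\GL_n)/\Gamma$, we may assume that $\Gamma=\GL_n$. Let $E=\Sup Z$, and let $E_m$ be the cofibre of $J^{\wedge m}\wedge E\to E$. It is a finite extension of objects $F^\vee\wedge E'$ with $E'$ compact, and $F^\vee$ is a retract of $F\wedge F^\vee\wedge F^\vee$. Thus $E_m\git\Gamma$ is a Segal spectrum by \eqref{eq:induction} and \rref{cor:torus}.

Fix $C$ and $N$. The spectrum $(E\git\Gamma)\langle N\rangle$ is bounded below by \eqref{eq:separation}. By \rref{lemm:null} and \rref{lemm:ghost}, there is an integer $m$ such that
\[
[C,(E\git\Gamma)\langle N\rangle/p]\to[C,(E_m\git\Gamma)\langle N\rangle/p]
\]
is injective. Choose $N'\ge N$ such that the transition map from $N'$ to $N$ vanishes for $E_m\git\Gamma$. Then it also vanishes for $E\git\Gamma$.
\end{proof}

\section{The Sullivan conjecture following Carlsson}
\label{sect:Sullivan}
\subsection{Finite spaces}
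\begin{para}
\label{p:finite}
By a \emph{finite $\Gm$-space} we mean the realization in $\Pc^G$ of a simplicial object $(Z_\bullet)_+$ of $\Sm^{\Gm}_+$ whose degeneracies are open and closed immersions, and which is degenerate above some dimension. Examples are $Z_+$, a variety pointed at a $\Gm$-fixed point (written as the cone of $S^0\to Z_+$), and smash products of those.

A finite $\Gm$-space is locally constant, because the $\Gm$-torsor induced by a $G$-torsor is trivial Zariski locally.
\end{para}

\begin{definition}
Let $\SH^{\veff}(U)\subset\SH(U)$ be the subcategory generated under colimits and extensions by the spectra of smooth $U$-schemes. We say that $Z\in\Pc$ is \emph{strongly connected} if it is connected and $\Su Z\in\Sigma^{2,1}\SH^{\veff}(k)$.
\end{definition}

\begin{lemma}
\label{lemm:strong}
Pointed $\Aa^1$-connected smooth varieties and $\Pp^1$-suspensions are strongly connected.
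\end{lemma}
\begin{proof}
The second case is clear. If $Z$ is $\Aa^1$-connected, its generic point is homotopic to the base point, and so the inclusion of some dense open subscheme $U$ is null-homotopic. Then $\Su Z$ is a retract of $\Su(Z/U)$. By purity, the latter is a finite extension of Thom spectra of vector bundles of positive rank.
\end{proof}

\subsection{The degree filtration}
In this section we fix an integer $s\ge1$.

\begin{para}
\label{p:chains}
For $Z,U\in\Sm^G$, the space $T^s(Z_+)(U)$ is the groupoid of equivariant diagrams
\[
U\leftarrow D_1\leftarrow\dots\leftarrow D_s\to Z,
\]
where the $D_i$ are finite \'etale over $U$ and each $D_{i+1}\to D_i$ is surjective. We call them \emph{chains}, and the degree of a chain is that of $D_s\to U$. A morphism $Z_+\to Z'_+$ acts by deleting the part of $D_s$ which is sent to the base point, and replacing each $D_i$ with the image of what remains.

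The chains of degree at most $n$ form a subfunctor $\Fil_n$ of $T^s$ on $\Sm^G_+$. We set $\Gr_n=\Fil_n/\Fil_{n-1}$ for $n\ge1$, and extend these functors to $\Pc^G$ by sifted colimits. Then $\Fil_0=*$ and $T^s=\colim_n\Fil_n$. Chains of finite sets of degree $n$ fall into finitely many isomorphism classes. Letting $\Gamma\subset\Sigma_n$ run over their automorphism groups, we have
\begin{equation}
\label{eq:Gr}
\Gr_n(Z_+)=\bigvee_\Gamma\,[Z^n/\Gamma]_+.
\end{equation}
\end{para}

The proof of the next lemma is that of Snaith's splitting \cite{Snaith}, by means of James--Hopf maps.

\begin{lemma}
\label{lemm:split}
For $X\in\Pc^G$, the morphism $\Su\Fil_nX\to\Su T^sX$ has a retraction in $\SH^G(k)$.
\end{lemma}
\begin{proof}
Given a chain over $U$ and $m\ge1$, let $U'\to U$ be the finite \'etale $G$-scheme of subsets of cardinality $m$ in $D_s$. The tautological subset and its images in the $D_i$ form a chain of degree $m$ over $U'$, and so a point of $T\Gr_m(Z_+)(U)$. This construction is compatible with pullbacks and with the morphisms of $\Sm^G_+$. It thus extends to a natural transformation $T^s\to T\Gr_m$, whose restriction to $\Fil_m$ is the projection to $\Gr_m$ followed by the unit.

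Using \rref{p:Bachmann}, we obtain morphisms $\Su T^sX\to\Su\Gr_mX$. By induction on $n$, the composite $\Su\Fil_nX\to\Su T^sX\to\bigoplus_{m\le n}\Su\Gr_mX$ is an equivalence.
\end{proof}

\begin{lemma}
\label{lemm:growth}
Let $X\in\Pc^G$ be locally constant, with $X^e$ and $X^G$ strongly connected. Then $(\Su\Gr_nX)\langle N\rangle$ is $(\lceil n/p\rceil-N)$-connective.
\end{lemma}
\begin{proof}
We use the norm functors $f_\otimes$ of \cite{BH}, for $f$ finite \'etale of degree $d$. They extend the Weil restriction, are symmetric monoidal, and commute with sifted colimits and $\Su$. They preserve $\SH^{\veff}$ by \cite[Proposition~13.3]{BH}, and take $\Sigma^{2,1}\Un$ to the Thom spectrum of a vector bundle of rank $d$. Thus $f_\otimes$ maps $\Sigma^{2,1}\SH^{\veff}$ into $\Sigma^{2d,d}\SH^{\veff}$.

Consider $U$ with trivial action, and an unlabelled chain $U\leftarrow D_1\leftarrow\dots\leftarrow D_s$ of degree $n$. The morphism $f\colon D_s/G\to U$ is finite \'etale, of degree at least $n/p$. Let $X'$ be the presheaf over $D_s/G$ given by the pullback of $X^G$ over $D_s^G$, and by the twist of $X$ over the complement. Its spectrum lies in $\Sigma^{2,1}\SH^{\veff}$, this being a Zariski local condition. We have
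\[
(\Gr_nX)^G=\colim_{(U,D_\bullet)}\pi_{U\sharp}f_\otimes X'.
\]
Indeed this holds by definition for $X=Z_+$, and both sides preserve sifted colimits. Thus $\Phi\Su\Gr_nX$ is $\lceil n/p\rceil$-connective.

In the same way each twist of $\Su\Gr_nX$ lies in $\Sigma^{2n,n}\SH^{\veff}$, so that the spectrum $(\Sph^{-NV}\wedge\Su\Gr_nX)_{hG}$ is $(n-N)$-connective. We conclude using \eqref{eq:separation}.
\end{proof}

\begin{proposition}
\label{prop:Ts}
Let $X$ be a finite $\Gm$-space, with $X^e$ and $X^G$ strongly connected. Then $\Su X$ and $\Su T^sX$ are Segal spectra.
\end{proposition}
\begin{proof}
Write $X$ as the realization of $(Z_\bullet)_+$, degenerate above dimension $d$. Then $(Z_\bullet)^n_+$ is degenerate above dimension $nd$, and its nondegenerate parts are open, closed and $\Sigma_n$-invariant. By \eqref{eq:Gr} the skeletal filtration of $\Gr_nX$ is finite, and its subquotients are finite wedges of suspensions of stacks as in \rref{th:Segal}. Thus $\Su\Gr_nX$ and $\Su\Fil_nX$ are Segal spectra. This includes $\Su X=\Su\Gr_1X$.

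Fix $C$ and $N$. By \rref{lemm:split} we have $\Su T^sX\simeq\Su\Fil_nX\oplus E_n$, where $E_n$ has an exhaustive filtration with subquotients $\Su\Gr_mX$ for $m>n$. By \rref{lemm:growth} we have $[C,E_n\langle N\rangle/p]=0$ when $n$ is large. For such $n$, choose $N'$ such that the transition map from $N'$ to $N$ vanishes for $\Su\Fil_nX$. It then vanishes on both summands.
\end{proof}

\subsection{Unstable concentration}
\begin{lemma}
\label{lemm:step}
Let $Y\in\Pc^G$ be locally constant, with $Y^e$ and $Y^G$ connected. If $E=\Su Y$ is a Segal spectrum, then $\kappa_{TY}$ is an equivalence.
\end{lemma}
\begin{proof}
Set $Q=\Om E$ and $Q_n=\Om(E/p^n)$. By \rref{cor:TQ} and \dref{lemm:formal}{f:1}, it will suffice to show that $\kappa_Q$ is an equivalence. Consider the commutative diagram
\[
\xymatrix{
\widehat{Q^G}\ar[r]\ar[d]_{\kappa_Q}&\lim_n\widehat{(Q_n)^G}\ar[d]&\lim_n(Q_n)^G\ar[l]\ar[d]\\
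(\widehat Q)^{hG}\ar[r]&\lim_n(\widehat{Q_n})^{hG}&\lim_n(Q_n)^{hG}\ar[l]
}
\]
The spectrum $E^G$ is $1$-connective by \rref{p:lc} and \eqref{eq:separation}, hence the upper arrows are equivalences by \rref{prop:loop}. Each twist of $E$ is locally the pullback of the $1$-connective spectrum $\Su Y^e$. Thus by \rref{prop:loop} again, the morphisms $\widehat Q\to\lim_n\widehat{Q_n}$ and $Q_n\to\widehat{Q_n}$ are equivalences on all twists. By \rref{p:twists} the lower arrows are equivalences. The right vertical arrow is an equivalence by \rref{p:Segal}.
\end{proof}

In view of \rref{p:finite} and \rref{lemm:strong}, the next statement contains Theorem~\ref{th:A}.

\begin{theorem}
\label{th:main}
Let $X$ be a finite $\Gm$-space such that $X^e$ and $X^G$ are strongly connected. Then $\kappa_X\colon\widehat{X^G}\to(\widehat X)^{hG}$ is an equivalence.
\end{theorem}
\begin{proof}
The cosimplicial object $X\to T^{\bullet+1}X$ becomes split in $\SH^G(k)$ by \rref{p:Bachmann}. Applying $\Phi$, resp.\ twisting, we see that its fixed points, resp.\ its twists, become split after $\Su$. By \dref{lemm:formal}{f:2} it follows that
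\[
\kappa_X\simeq\Tot\kappa_{T^{\bullet+1}X}.
\]
For each $s\ge0$, the object $Y=T^sX$ satisfies the assumptions of \rref{lemm:step}, by \rref{cor:TQ} and \rref{prop:Ts}. Thus each $\kappa_{T^{s+1}X}$ is an equivalence, and so is $\kappa_X$.
\end{proof}

\begin{para}
Let us call a pointed motivic space \emph{resolvable} if it is the limit of a tower starting with $X_0=*$, where $X_{n+1}$ is the fibre of a morphism $X_n\to\Om N_n$, and the spectra $N_n\in\SH(k)$ are $2$-connective, with connectivity tending to infinity. A simply connected space whose homotopy sheaves underlie homotopy modules is resolvable, by its Postnikov tower.
\end{para}

\begin{corollary}
\label{cor:Miller}
Let $X$ be the motivic localization of a strongly connected finite space (with trivial action). Then $\underline{\Map}_*(BG,\widehat X)$ is contractible. If $X$ is resolvable, then $\underline{\Map}_*(BG,X)$ is contractible.
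\end{corollary}
\begin{proof}
For the trivial action, $\kappa_X$ is the inclusion of the constant maps $\widehat X\to\underline{\Map}(BG,\widehat X)$. It is a section of the evaluation at the base point, so the first statement follows from \rref{th:main}.

The stack $BG$ is the quotient of $\Gm$ by $\Gm$ acting with weight $p$, and its base point is induced by the $p$-th power map from $\Gm$ with the action of weight one. By \rref{p:conn} this implies that $(\Su BG)[1/p]=0$. Thus for every $N\in\SH(k)$, the morphism $N\to\lim_mN/p^m$, on whose fibre $p$ is invertible, induces an equivalence on $\underline{\Hom}(\Su BG,-)$.

Assume that $X$ is resolvable. By \rref{prop:loop}, \rref{lemm:fibration} and induction on $n$, the morphism $X_n\to\widehat{X_n}$ induces an equivalence on $\underline{\Map}_*(BG,-)$. By \dref{lemm:formal}{f:5} so does $X\to\widehat X$, which gives the second statement.
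\end{proof}

\end{document}
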